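\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\oc}{\hat{\mathbb C}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\BD}{BD}
\DeclareMathOperator{\CV}{CV}
\DeclareMathOperator{\PCV}{PCV}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dimensions of Julia sets of rational semigroups]
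{Dimensions of Julia Sets of Rational Semigroups without Hyperbolicity or Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Bishop--Jones theorem for semigroups of rational maps. Let $G$ be a rational semigroup which contains a map of degree at least two other than a power, Chebyshev or Latt\`es map, and whose exceptional set lies in the Fatou set. Then the Hausdorff dimension of the radial Julia set of $G$ is the minimum of $2$ and the critical exponent of $G$, with $1$ in place of $2$ when the Julia set lies in a circle. No separation condition and no form of hyperbolicity is assumed. The semigroup may have relations, M\"obius elements and recurrent critical points, and it need not be countable. For finitely generated semigroups we identify the critical exponent by means of the topological pressure. If backward images of small disks shrink exponentially, as in the semi-hyperbolic case, the formula gives the Hausdorff, packing and box dimensions of the whole Julia set. As a further consequence, a semigroup whose Julia set has less than full dimension is discrete.
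\end{abstract}

\maketitle

\section{Introduction}

By a rational semigroup we mean a non-empty set $G$ of non-constant rational maps of the Riemann sphere $\oc$ which is closed under composition. Its Fatou set $F(G)$ is the largest open set on which $G$ is a normal family, and its Julia set is $J(G):=\oc\setminus F(G)$. We write $G=\langle f_1,\ldots,f_u\rangle$ when $G$ is generated by $f_1,\ldots,f_u$. The basic theory is due to Hinkkanen and Martin \cite{HM}. One always has $g^{-1}(J(G))\subset J(G)$ for $g\in G$, and in the finitely generated case
\begin{equation}\label{eq:bss}
J(G)=f_1^{-1}(J(G))\cup\cdots\cup f_u^{-1}(J(G)).
\end{equation}
The size of $J(G)$ matters in random complex dynamics, because this is the set on which the probability of converging to a given attractor can vary (see \cite{S3}).

There are two obstacles to computing the dimension of $J(G)$. The pieces in \eqref{eq:bss} may overlap, and the maps need not expand. Sumi \cite{S2} proved Bowen's formula for expanding semigroups with the open set condition, where both obstacles are absent. Sumi and Urba\'nski \cite{SU1} admitted non-recurrent critical points. They showed that for semi-hyperbolic semigroups with the nice open set condition, the Hausdorff, packing and box dimensions of $J(G)$ equal the critical exponent of the Poincar\'e series and the zero of the pressure. This theory was developed further by Atnip, Sumi and Urba\'nski \cite{ASU}. Jaerisch and Sumi \cite{JS} treated certain infinitely generated and non-hyperbolic semigroups, again under a separation condition. In the presence of overlaps, Sumi and Urba\'nski \cite{SU2} obtained Bowen's formula for almost every member of a transversal family of expanding semigroups, and Nakajima \cite{Na} has studied exact dimensionality of measures for expanding semigroups.

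In two neighboring theories no expansion is needed, provided that one looks at the radial part of the limit set. Bishop and Jones \cite{BJ} proved that the radial limit set of every non-elementary Kleinian group has dimension equal to the critical exponent. For a single rational map there are corresponding results of Przytycki \cite{Pr}, McMullen \cite{McM}, and Przytycki, Rivera-Letelier and Smirnov \cite{PRS}. Overlaps do not arise in these settings.

In this paper we prove such a theorem for rational semigroups, removing both obstacles together. The precise statement is Theorem~\ref{main}.

The proof produces, inside any semigroup under consideration, finite systems of inverse branches which carry almost the full critical exponent and are exponentially separated in the sense of Hochman \cite{Ho}. The dimension of such a system is given by theorems of Rapaport \cite{Ra} and of Feng and Rapaport \cite{FR}, which we use as black boxes. For similarities of the line, exponential separation has recently been shown to be unnecessary \cite{KK,OAI}; we do not use those results. Our main new tool is a cancellation theorem (Proposition~\ref{cancel}). For a suitable $f\in G$ and large $\ell$, it says that a local solution $T$ of
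\[
B\circ f^\ell\circ T=A\circ f^\ell \qquad (A,B\in G)
\]
which is close to the identity must be the identity. Its only hypothesis on $A$ and $B$ is that $A$ be injective on one disk of radius $e^{-\ell^2}$. In particular it does not involve their degrees or critical points, and this is why hyperbolicity and finite generation can be dropped.

Three ideas are borrowed. The cancellation theorem rests on Levin's finiteness theorem for local symmetries of Julia sets \cite{Le}. Deducing exponential separation from the separation of limiting shapes (Lemma~\ref{expsep}) is the idea behind the dual systems of B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}; see also K\"aenm\"aki \cite{Ka}. Comparing Poincar\'e sums along paths which avoid critical values (Lemma~\ref{path}) goes back to \cite{Pr,PRS}.

We now fix the notation needed for the main result. Spherical disks are written $B_s(x,r)$, the sphere has diameter $\pi$, and $|g'|_s$ is the norm of the derivative in the spherical metric. We write $\CV(g)$ for the set of critical values of $g$, and put
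\[
G^*:=G\cup\{\id\},\qquad \PCV(G):=\overline{\bigcup_{g\in G}\CV(g)}.
\]
The exceptional set $E(G)$ consists of the points whose backward orbit under $G$ is finite. A rational map of degree at least two is called \emph{integrable} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. All other maps of degree at least two are called \emph{non-integrable}. We set $d(G):=1$ if $J(G)$ is contained in a circle of $\oc$, and $d(G):=2$ otherwise. An \emph{inverse branch of $G$} is a holomorphic map $\varphi$ on a domain such that $g\circ\varphi=\id$ for some $g\in G$. Note that $\varphi$ is univalent and determines $g$.

\begin{dfn}
The \emph{radial Julia set} $J_r(G)$ consists of the points $z$ for which there are $r>0$, points $x_n\in J(G)$, and inverse branches $\varphi_n$ of $G$ on $B_s(x_n,r)$, such that $\varphi_n(x_n)=z$ and $\diam\varphi_n(B_s(x_n,r))\to0$.
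\end{dfn}

\begin{dfn}
For $x\in J(G)$ and $0<r<1$, let $\cB(x,r)$ be the set of inverse branches of $G$ on $B_s(x,r)$ whose image has diameter at most $1$. The \emph{critical exponent} of $G$ is
\[
\delta(G):=\inf\Bigl\{t\ge0:\sum_{\varphi\in\cB(x,r)}|\varphi'(x)|_s^t<\infty
\text{ for all $x$ and $r$}\Bigr\}\in[0,\infty].
\]
\end{dfn}

\begin{dfn}[\cite{S2,SU1}]
Put $L_g(z,t):=\sum_{g(y)=z}|g'(y)|_s^{-t}$. The \emph{Poincar\'e exponent} $s_0(G)$ is the infimum of all $t\ge0$ such that $\sum_{g\in G}L_g(z,t)<\infty$ for some $z\in\oc$.
\end{dfn}

\begin{dfn}\label{defP}
Let $G=\langle f_1,\ldots,f_u\rangle$. For a word $\omega$ of length $n$ write $f_\omega:=f_{\omega_n}\circ\cdots\circ f_{\omega_1}$, and let $G_n$ be the set of distinct maps of this form. Fix $g_0\in G$ of degree at least two and put $Z(g):=\CV(g\circ g_0)$. The \emph{pressure} at $z\in\oc$ is
\[
P_z(t):=\limsup_{n\to\infty}\frac1n\log
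\sum\bigl\{L_g(z,t): g\in G_n,\ \dist(z,Z(g))\ge n^{-2}\bigr\}.
\]
We say that $G$ has \emph{exponential shrinking} if there are $R,C,\alpha>0$ such that, for all $x\in J(G)$ and $g\in G_n$, every component of $g^{-1}(B_s(x,R))$ has diameter at most $Ce^{-\alpha n}$.
\end{dfn}

If $z\notin\PCV(G)$, the restriction involving $Z(g)$ is void for large $n$. If moreover $G$ is free on its generators, then $P_z(t)$ is the pressure of \cite{SU1}. For one generator, exponential shrinking is a form of the topological Collet--Eckmann condition.

\begin{thm}\label{main}
Let $G$ be a rational semigroup which contains a non-integrable map and satisfies $E(G)\subset F(G)$. Then the following hold.
\begin{itemize}
\item[(a)] $\HD(J_r(G))=\min\{\delta(G),d(G)\}$.
\item[(b)] $\delta(G)\le s_0(G)$, with equality if $J(G)\not\subset\PCV(G)$.
\item[(c)] Suppose that $G$ is finitely generated. For each $t\ge0$ there is a number $P(t)$ such that $P_z(t)=P(t)$ for Lebesgue almost every $z$ and for every $z\notin\PCV(G)$. We have $P(t)>0$ for $t<\delta(G)$ and $P(t)\le0$ for $t>\delta(G)$.
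\item[(d)] If $G$ is finitely generated and has exponential shrinking, then
\[
\HD(J(G))=\PD(J(G))=\BD(J(G))=\min\{\delta(G),d(G)\}.
\]
\end{itemize}
Here $\HD$, $\PD$ and $\BD$ stand for the Hausdorff, packing and box dimensions.
\end{thm}

By Lemma~\ref{marker1} below, the condition $E(G)\subset F(G)$ is a restriction only when $G$ is conjugate to a semigroup of polynomials. It then says that $J(G)$ is bounded, which is automatic for a compact family of generators of degree at least two. The non-integrable element cannot be dispensed with (Example~\ref{exmon}). Nor can $J_r(G)$ be replaced by $J(G)$ in (a), even for one quadratic polynomial \cite{AL}.

Our first corollary is the dimension formula of \cite{SU1} with no open set condition.

\begin{cor}\label{corsh}
Let $G$ be a finitely generated semi-hyperbolic rational semigroup which contains a non-integrable map. Suppose that $F(G)\ne\emptyset$ and that the M\"obius elements of $G$ are loxodromic. Then
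\[
\HD(J(G))=\PD(J(G))=\BD(J(G))=\min\{s_0(G),d(G)\}.
\]
\end{cor}

The second concerns semigroups which are far from hyperbolic.

\begin{cor}\label{cordisc}
Let $G$ be as in Theorem~\ref{main}. Then $\HD(J_r(G))=\HD(J(G))=d(G)$ in each of the following cases.
\begin{itemize}
\item[(a)] $G$ contains a sequence of distinct maps which converges uniformly on $\oc$.
\item[(b)] $J(G)$ meets a Siegel disk or a Herman ring of an element of $G$.
\item[(c)] $J_r(G)$ contains an attracting fixed point, with non-zero multiplier, of an element of $G$ of degree at least two.
\end{itemize}
\end{cor}

Section~\ref{s:pre} collects known tools, and Section~\ref{s:marker} selects the map $f$. The cancellation theorem is proved in Section~\ref{s:cancel}. Parts (a) and (b) of Theorem~\ref{main} are proved in Section~\ref{s:branches}, and parts (c) and (d) in Section~\ref{s:pressure}. Section~\ref{s:ex} contains examples.

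\section{Preliminaries}\label{s:pre}

We write $r\D:=\{|z|<r\}$. For maps between bounded plane domains we use Euclidean derivatives, which are comparable to the spherical ones.

\subsection{Distortion}

We use Koebe's theorems freely, together with the next two lemmas.

\begin{lem}\label{koebe}
Let $v_1\neq v_2$ be points of $\oc$. There is $C>0$ with the following property. If $\rho\le1$ and $\varphi:B_s(z,\rho)\to\oc\setminus\{v_1,v_2\}$ is univalent, then both $|\varphi'|_s$ and the norm of the gradient of $\log|\varphi'|_s$ are at most $C/\rho$ at $z$.
\end{lem}

\begin{proof}
We may assume that $z=0$ and $\{v_1,v_2\}=\{0,\infty\}$. By Koebe's theorems, $|\varphi'/\varphi|$ and $|\varphi''/\varphi'|$ are $O(1/\rho)$ at $0$. Both claims follow.
\end{proof}

\begin{lem}\label{cartan}
Let $V$ be holomorphic on $3\D$ with $|V|\le1$ and $\max_{\overline\D}|V|=e^{-N}$, where $1\le N<\infty$. Then the set $Z$ of zeros of $V$ in $2\D$ has at most $CN$ elements, and
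\[
|V'(z)/V(z)|\le CN\bigl(1+\dist(z,Z)^{-1}\bigr)\qquad(z\in\D),
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Jensen's formula, centered at a point of $\overline\D$ where $|V|=e^{-N}$, bounds the number of zeros, counted with multiplicity. Let $B$ be the Blaschke product of $2\D$ with these zeros. Then $B'/B$ satisfies the required estimate. The function $-\log|V/B|$ is non-negative and harmonic on $2\D$, and is at most $N$ at a point of $\overline\D$. By Harnack's inequality its gradient is $O(N)$ on $\D$.
\end{proof}

\subsection{Iteration of a single map}

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J(f)$, exceptional set $E(f)$ and measure of maximal entropy $\mu_f$. A point is \emph{postcritical} for $f$ if it is a critical value of some iterate. There are only countably many such points, and only finitely many of them are periodic.

\begin{fact}[\cite{FLM,Ly}]\label{equi}
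Let $X$ be a compact set disjoint from $E(f)$. The normalized counting measures on $f^{-n}(a)$, with multiplicities, converge to $\mu_f$ uniformly in $a\in X$. In particular, if an open set $W$ meets $J(f)$, then $f^n(W)\supset X$ for all large $n$.
\end{fact}

\begin{fact}[{Levin \cite{Le}; see \cite[\S\S2.2--2.3]{DFG} for this form}]\label{levin}
Let $f$ be non-integrable and let $W$ be a domain which meets $J(f)$. Only finitely many univalent maps $\sigma:W\to\oc$ satisfy $\sigma^*\mu_f=\mu_f$ on $W$.
\end{fact}

\begin{fact}[Eremenko and van Strien \cite{EvS}]\label{evs}
If all repelling cycles of $f$ have real multipliers, then $J(f)$ lies in a circle or $f$ is a Latt\`es map.
\end{fact}

Let $e_f(v)$ be the least common multiple of the local degrees of $f$ at the points of $f^{-1}(v)$, and put $\vartheta(f):=\sum_v(1-1/e_f(v))$. Clearly $\vartheta(f\circ h)\ge\vartheta(f)$ for every non-constant rational map $h$. The classification of maps with parabolic orbifold gives the following.

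\begin{fact}[\cite{DH,Mi}]\label{orb}
The map $f$ is integrable if and only if $\vartheta(f^n)\le2$ for all $n$.
\end{fact}

The next lemma is the standard count of inverse branches from \cite{FLM,Ly}.

\begin{lem}\label{tree}
Let $\Gamma\subset\oc$ be a finite topological tree containing no postcritical point of $f$, and let $W$ be an open set which meets $J(f)$. Then $\Gamma$ has a neighborhood on which, for every large $r$, the map $f^r$ has an inverse branch with values in $W$.
\end{lem}

\begin{proof}
Take an open set $W'\Subset W$ with $\mu_f(W')>0$, and take $r_1$ with $2d^{1-r_1}<\mu_f(W')/4$. Let $\Omega$ be a simply connected neighborhood of $\Gamma$ disjoint from $\CV(f^{r_1})$, and let $N_r$ be the number of inverse branches of $f^r$ on $\Omega$. These branches have disjoint images, so $N_{r+1}\ge d(N_r-(2d-2))$. Hence $N_r\ge(1-2d^{1-r_1})d^r$ for $r\ge r_1$.

Fix $a\in\Gamma$. It is not exceptional, since exceptional points are postcritical. By Fact~\ref{equi}, for large $r$ at least $\mu_f(W')d^r/4$ of the branches send $a$ into $W'$. One of these has image of area $O(d^{-r})$. By Koebe's theorem it maps a fixed smaller neighborhood of $\Gamma$ into $W$ when $r$ is large.
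\end{proof}

\subsection{Exponentially separated systems}

By a \emph{system} we mean a finite family $\Theta=\{\theta_i\}$ of univalent maps $2\D\to\frac12\D$. These maps are contractions of $\overline\D$. For a word $u$ of length $m$ put $\theta_u:=\theta_{u_1}\circ\cdots\circ\theta_{u_m}$. Let $K_\Theta$ be the attractor, and let $s(\Theta)$ be the zero of
\[
t\mapsto\lim_{m\to\infty}\frac1m\log\sum_{|u|=m}\max_{\overline\D}|\theta_u'|^t .
\]
We call $\Theta$ \emph{exponentially separated} if there is $c>0$ such that $\max_{[-1,1]}|\theta_u-\theta_v|\ge c^m$ for all $m$ and all distinct words $u,v$ of length $m$. The same bound then holds for the maximum over $\overline\D$.

\begin{thm}\label{black}
Let $\Theta$ be an exponentially separated system whose maps have no common fixed point.
\begin{itemize}
\item[(a)] \textup{(Rapaport \cite{Ra})} If every $\theta_i$ is real on $[-1,1]$, then $\HD(K_\Theta)=\min\{1,s(\Theta)\}$.
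\item[(b)] \textup{(Feng and Rapaport \cite{FR})} Suppose that no regular real-analytic curve, closed in $\D$, is invariant under all the $\theta_i$, and that $\Theta$ is not holomorphically conjugate to a system of homotheties. Then $\HD(K_\Theta)=\min\{2,s(\Theta)\}$.
\end{itemize}
\end{thm}

Both hypotheses of (b) hold if some $\theta_i$ has a non-real multiplier at its fixed point. Indeed, homotheties have real multipliers, and an invariant curve would pass through that fixed point with an invariant tangent line.

\section{Choice of a Marker}\label{s:marker}

Until the end of Section~\ref{s:pressure} we work under the hypothesis of Theorem~\ref{main}.

\medskip\noindent{\bf Assumption ($*$):} $G$ contains a non-integrable map, and $E(G)\subset F(G)$.
\medskip

Call a point $a$ \emph{total} for $g$ if $g^{-1}(g(a))=\{a\}$. It is total for $g\circ h$ exactly when it is total for $h$ and $h(a)$ is total for $g$. A map $g$ of degree at least two has at most two total points, and it follows that the total points of $g^3$ are those of $E(g)$.

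\begin{lem}\label{marker1}
There is $f\in G$ such that, for every $h\in G^*$, the map $f\circ h$ is non-integrable, has at least three critical points, and satisfies $E(f\circ h)=E(G)$. Moreover $\#E(G)\le1$, and $h^{-1}(E(G))=E(G)$ for all $h\in G$.
\end{lem}

\begin{proof}
Among the elements of degree at least two, choose $g_2$ with $\#E(g_2)$ minimal, and replace it by its third iterate. Let $h\in G$. The points of $E(g_2\circ h\circ g_2)$ are total for $g_2$, so this set equals $E(g_2)$ by minimality. Hence every point of $E(g_2)$ is total for $h$ and is mapped by $h$ into $E(g_2)$. Thus $h^{-1}(E(g_2))=E(g_2)$, and therefore $E(g_2)=E(G)$. A map with two exceptional points is integrable, so $\#E(G)\le1$.

By Fact~\ref{orb} there is $g_1\in G$ with $\vartheta(g_1)>2$. Put $f:=g_1\circ g_2$. Then $\vartheta(f\circ h)>2$, so $f\circ h$ is non-integrable and has at least three critical values. A total point of $f\circ h$ lies in $h^{-1}(E(g_2))=E(G)$, whence $E(f\circ h)=E(G)$.
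\end{proof}

By Assumption ($*$), Fact~\ref{equi} applies to each of the maps $f\circ h$ with $X=J(G)$.

\begin{lem}\label{marker2}
There is a non-integrable $f\in G$, with at least three critical points and $E(f)=E(G)$, which has a repelling fixed point $p$ that is not postcritical for $f$. If $d(G)=2$, the multiplier at $p$ can be taken to be non-real.
\end{lem}

\begin{proof}
Let $f$ be as in Lemma~\ref{marker1}. If $d(G)=1$, an iterate of $f$ will do. Let $d(G)=2$.

We claim that $J(f\circ h)$ lies in no circle for some $h\in G^*$. Suppose otherwise, and let $\Sigma$ be the circle containing $J(f)$. Fix $h\in G$ and put $Y_k:=(h\circ f^k)^{-1}(J(f))$. If an open set meets $Y_k$, then for large $n$ its image under $f^n\circ h\circ f^k$ contains $J(G)$, so it meets the Julia set of this map. Hence $Y_k$ lies in a limit of circles, that is, in a circle $\Sigma_k$. Every open set meeting $J(f)$ meets $Y_k$ for large $k$, so $\Sigma_k\to\Sigma$.

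Let $\iota_k$ and $\iota$ be the reflections in $\Sigma_k$ and $\Sigma$. The identities $f\circ\iota_{k+1}=\iota_k\circ f$ and $f\circ\iota=\iota\circ f$ hold on infinite sets, hence everywhere. So the M\"obius maps $M_k:=\iota\circ\iota_k$ tend to the identity and satisfy $f\circ M_{k+1}=M_k\circ f$. Since $M_{k+1}$ permutes the critical points of $f$, we get $M_k=\id$ for large $k$, and then for all $k$ by downward induction. Thus $h^{-1}(J(f))\subset\Sigma$ for all $h\in G$. By Montel's theorem $J(G)\subset\Sigma$, a contradiction. The claim is proved.

Replace $f$ by such a map $f\circ h$. By Fact~\ref{evs}, after passing to an iterate, $f$ has a repelling fixed point with non-real multiplier $\lambda$. We work in a linearizing coordinate at this point. Choose $q\ne0$ near $0$ and $j$ with $f^j(q)=0$, and write $f^j(z)=(c+o(1))(z-q)^e$ near $q$, with $c\neq0$. For large $k$, the equation $\lambda^kf^j(z)=z$ has a solution $z_k\ne q$ with $z_k\to q$. It is a fixed point of $f^{j+k}$ with multiplier $(eq+o(1))/(z_k-q)$. The $e$-th power of this multiplier is $(c'+o(1))\lambda^k$ with $c'\ne0$. So infinitely many distinct points $z_k$ are repelling with non-real multiplier. One of them is not postcritical, and we replace $f$ by the corresponding iterate.
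\end{proof}

We fix this map $f$, which we call the \emph{marker}. We conjugate $G$ by a M\"obius map so that the following hold.
\begin{itemize}
\item $p=0$, and the inverse branch $\eta$ of $f$ fixing $0$ is defined on $4\D$ and satisfies $|\eta(z)|\le c|z|$ there, for some $c<1$.
\item If $E(G)\neq\emptyset$, then $E(G)=\{\infty\}$. In this case $G$ consists of polynomials and $J(G)\subset R_*\D$ for some $R_*$.
\item If $d(G)=1$, then $J(G)\subset\R\cup\{\infty\}$.
\end{itemize}
The last two requirements are compatible. Indeed, $f$ commutes with the reflection in a circle containing $J(G)$, so a unique exceptional point lies on that circle. Since M\"obius maps are bi-Lipschitz, conjugation does not change dimensions or critical exponents.

Every open set meeting $J(f)$ contains an iterated preimage of $0$, and $0$ is not postcritical. Composing the corresponding local inverse with powers of $\eta$, we obtain the following.

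\begin{lem}\label{access}
If an open set $W$ meets $J(f)$, then for every large $k$ the map $f^k$ has an inverse branch $4\D\to W$.
\end{lem}

In particular, some iterate of $f$ has two inverse branches $\kappa_0,\kappa_1:4\D\to\frac12\D$ with disjoint images. Their $2^m$ compositions of length $m$ have disjoint images as well. This gives the next lemma.

\begin{lem}\label{avoid}
There is $C>0$ with the following property. For every set $Z$ of at most $N$ points, $N\ge2$, there is a composition $\kappa$ of $\lceil\log_2(N+1)\rceil$ of the maps $\kappa_0,\kappa_1$ such that $\kappa(4\D)\cap Z=\emptyset$. It satisfies $|\kappa'|\ge N^{-C}$ on $\D$ and $\dist(\kappa(\D),Z)\ge N^{-C}$.
\end{lem}

\section{Local Symmetries and Cancellation}\label{s:cancel}

Call $A\in G^*$ \emph{$\ell$-admissible} if it is injective on some disk of radius $e^{-\ell^2}$ contained in $\D$. We first show that the maps $A\circ f^\ell$ have no small local symmetries.

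\begin{lem}\label{nss}
Let $W$ be a disk which meets $J(f)$. Let $\ell_k\to\infty$, let $A_k$ be $\ell_k$-admissible, and put $R_k:=A_k\circ f^{\ell_k}$. Suppose that holomorphic maps $\sigma_k$ converge to the identity uniformly on $W$ and satisfy $R_k\circ\sigma_k=R_k$. Then $\sigma_k=\id$ for all large $k$.
\end{lem}

\begin{proof}
Suppose not. We pass to a subsequence with $\sigma_k\ne\id$ and omit the index $k$. Conjugating by a fixed inverse branch of some $f^j$, given by Lemma~\ref{access}, we may assume that $\sigma\to\id$ uniformly on $3\D$ and that $R\circ\sigma=R$, where now $R:=A\circ f^{\ell-j}$. Put $V:=\sigma-\id$ and $\max_{\overline\D}|V|=e^{-N}$, so that $N\to\infty$.

Let $\Delta$ be the disk in the definition of admissibility. The set $\eta^{\ell-j}(\Delta)\subset\D$ contains a disk of radius $e^{-O(\ell^2)}$, and $R$ is injective on this disk. If $\sigma$ mapped the center of the disk into the disk, it would be the identity near the center, hence everywhere. Therefore
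\begin{equation}\label{eq:N}
N=O(\ell^2).
\end{equation}

Apply Lemma~\ref{avoid} to the zeros of $V$ in $2\D$. By Lemma~\ref{cartan}, the resulting map $\kappa$ is a composition of length $O(\log N)$, and $|V'/V|\le N^{O(1)}$ on $\kappa(\D)$. Put $\psi:=\kappa\circ\eta^i$, where $i:=\lceil(\log N)^2\rceil$, and put $V_0:=V(\psi(0))\ne0$. The set $\psi(4\D)\subset\kappa(\D)$ has diameter smaller than every power of $1/N$, while $|\psi'(0)|\ge e^{-O((\log N)^2)}$. Thus
\begin{equation}\label{eq:V}
V=(1+o(1))V_0\ \text{ on }\psi(4\D),\qquad V_0/\psi'(0)\to0 .
\end{equation}
Also $R\circ\psi=A\circ f^{\ell'}$ with $\ell'=\ell-O((\log N)^2)$, and $\ell'\to\infty$ by \eqref{eq:N}.

Along a subsequence, $(\psi-\psi(0))/\psi'(0)$ converges to a univalent map $\psi_\infty$ on $4\D$, and the direction of $V_0/\psi'(0)$ converges to a unit complex number $w$. Fix a small $s>0$ and let $n:=\lfloor s|\psi'(0)/V_0|\rfloor$. By \eqref{eq:V} and Koebe's theorem, the first $n$ iterates of $\sigma$ map $\psi(\D)$ into $\psi(2\D)$, and $\sigma^n(z)=z+(1+o(1))nV_0$ on $\psi(\D)$. Hence
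\[
\psi^{-1}\circ\sigma^n\circ\psi\longrightarrow \sigma^{(s)}:=\psi_\infty^{-1}\circ(\psi_\infty+sw)\quad\text{on }\D .
\]
The maps on the left are univalent and leave $A\circ f^{\ell'}$ invariant. So they preserve the normalized counting measure on the zeros of $A\circ f^{\ell'}$, taken with multiplicities. Since $A^{-1}(0)\subset J(G)$, these measures converge to $\mu_f$ by Fact~\ref{equi}. Therefore $(\sigma^{(s)})^*\mu_f=\mu_f$ on $\D$ for every small $s$. This contradicts Fact~\ref{levin}.
\end{proof}

\begin{prop}[Cancellation]\label{cancel}
Let $D$ be a disk centered at $0$. There are $\e>0$ and $\ell_0$ with the following property. Let $\ell\ge\ell_0$, let $A,B\in G^*$ with $A$ being $\ell$-admissible, and let $T:D\to\C$ be holomorphic. If
\[
|T-\id|<\e\quad\text{and}\quad B\circ f^\ell\circ T=A\circ f^\ell\quad\text{on }D,
\]
then $T=\id$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples $\ell_k,A_k,B_k,T_k$ with $\ell_k\to\infty$ and $T_k\to\id$. Put $R_k:=A_k\circ f^{\ell_k}$ and $\tilde R_k:=B_k\circ f^{\ell_k}$. We shall push $T_k$ forward by a fixed iterate of $f$ and show that the result is a M\"obius map.

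\smallskip
\emph{Step 1: the germs agree.} Fix $r\ge1$ and a point $y\in J(f)$ which is not postcritical. Let $x,x'\in D\cap f^{-r}(y)$, and let $\tau$ be the germ with $\tau(x)=x'$ and $f^r\circ\tau=f^r$. For large $k$, both $R_k$ and $\tilde R_k$ are invariant under $\tau$, and $\tilde R_k\circ T_k=R_k$. Hence
\[
\sigma_k:=\tau^{-1}\circ T_k^{-1}\circ\tau\circ T_k
\]
satisfies $R_k\circ\sigma_k=R_k$. It tends to the identity on a fixed disk about $x\in J(f)$. By Lemma~\ref{nss}, $\tau\circ T_k=T_k\circ\tau$ for large $k$. It follows that, for large $k$, the germ of $f^r\circ T_k\circ f^{-r}$ at $y$ is the same for all branches of $f^{-r}$ which send $y$ into $D$.

\smallskip
\emph{Step 2: a covering by long domains.} Suppose first that $E(G)=\emptyset$, and put $X:=\oc$. For the purpose of this construction, choose the coordinate so that $\infty$, like $0$, is a point of $J(f)$ which is not postcritical. We call $0$ and $\infty$ the \emph{poles}. For $\phi\in\R/2\pi\mathbb Z$, let $\Gamma_\phi$ be the closure of the arc
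\[
s\longmapsto s\exp\bigl(i\phi+i\gamma s/(1+s)\bigr),\qquad 0<s<\infty .
\]
We choose $\gamma\in\R$ outside a countable set, so that each $\Gamma_\phi$ contains at most one postcritical point. For small $\rho>0$ let
\[
U_{\phi,\rho}:=\{|z|<\rho\}\cup\{|z|>1/\rho\}\cup\bigcup_{|\phi'-\phi|<\rho}\Gamma_{\phi'} .
\]
If $E(G)=\{\infty\}$, put instead $X:=100R_*\D$ and let $0$ be the only pole. In this case we cut the arcs off at $\partial X$, omit the set $\{|z|>1/\rho\}$, and intersect $U_{\phi,\rho}$ with $X$. In both cases the sets $U_{\phi,\rho}$ are domains, and each component of the intersection of two of them contains a pole.

We claim that for each $\phi$ there is $\rho$ such that, for all large $r$, some component of $f^{-r}(U_{\phi,\rho})$ lies in $D$. If $\Gamma_\phi$ has no postcritical point, this is Lemma~\ref{tree}. Otherwise let $v$ be its postcritical point. Since $v\notin E(f)$, the cardinality of $f^{-m}(v)$ tends to infinity. On the other hand, $f^{-m}(v)$ contains only boundedly many postcritical points, because $f^m$ is injective on every infinite forward orbit. So for some $m$ there is $v'\in f^{-m}(v)$ which is not postcritical.

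The map $f^m$ is unramified over $\Gamma_\phi\setminus\{v\}$. Hence the component $\Gamma'$ of $f^{-m}(\Gamma_\phi)$ through $v'$ is a star with center $v'$, and it contains no postcritical point. For small $\rho$, some component of $f^{-m}(U_{\phi,\rho})$ lies in the neighborhood of $\Gamma'$ provided by Lemma~\ref{tree}. This proves the claim.

By compactness of the circle, finitely many of these domains, say $U_1,\ldots,U_q$, cover $X$. Fix $r$ so large that the claim holds for all of them, with both $r$ and $r+1$.

\smallskip
\emph{Step 3: descent.} Let $U_i'\subset D$ be a component of $f^{-r}(U_i)$. The map $f^r:U_i'\to U_i$ is proper. By Step 1, for large $k$ the function $f^r\circ T_k$ is constant on its fibers over points near $0$. By analytic continuation it is constant on all fibers. So there is a holomorphic map $M_{k,i}:U_i\to\oc$ with $M_{k,i}\circ f^r=f^r\circ T_k$ on $U_i'$. By Step 1 again, these maps have the same germs at the poles, and so they agree on the intersections $U_i\cap U_j$. They define a holomorphic map $M_k:X\to\oc$, and $M_k\to\id$ locally uniformly on $X$.

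If $X=\oc$, then $M_k$ is a M\"obius map for large $k$. We show that this is also true in the polynomial case. The polynomials $Q:=A_k\circ f^{\ell_k-r}$ and $\tilde Q:=B_k\circ f^{\ell_k-r}$ satisfy $\tilde Q\circ M_k=Q$, and their zeros lie in $J(G)\subset R_*\D$. The argument principle on $|z|=80R_*$ shows that they have the same degree $n$. If $z_1,\ldots,z_n$ are the zeros of $Q$, put
\[
\beta(z):=z\prod_{j=1}^n(1-z_j/z)^{1/n}\qquad(|z|>R_*),
\]
and define $\tilde\beta$ from $\tilde Q$ in the same way. Both functions differ from the identity by at most $2R_*$ on $|z|\ge10R_*$. Hence they are univalent on $|z|>20R_*$, and the images of this region contain $\{|z|>25R_*\}$. Now $Q$ and $\tilde Q$ are constant multiples of $\beta^n$ and $\tilde\beta^n$. So $\tilde\beta\circ M_k=c\beta$ near $|z|=80R_*$, with a constant $c$ satisfying $|c|>1/2$. The formula $\tilde\beta^{-1}\circ(c\beta)$ extends $M_k$ to $|z|\ge80R_*$, with a simple pole at $\infty$. Thus $M_k$ is affine.

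\smallskip
\emph{Step 4: conclusion.} We have found M\"obius maps $M_k\to\id$ with $M_k\circ f^r=f^r\circ T_k$ on $D$. In the same way there are M\"obius maps $\tilde M_k$ with $\tilde M_k\circ f^{r+1}=f^{r+1}\circ T_k$. Then $\tilde M_k\circ f=f\circ M_k$, so $M_k$ permutes the critical points of $f$. There are at least three of them, whence $M_k=\id$ for large $k$. Thus $f^r\circ T_k=f^r$. Restricting to a disk on which $f^r$ is injective, we get $T_k=\id$ for large $k$. This contradiction finishes the proof.
\end{proof}

\section{Inverse Branches and the Radial Julia Set}\label{s:branches}

We begin by moving all inverse branches to a single disk. Let $\cS$ be the set of inverse branches $\chi:2\D\to\D\setminus\{0\}$ of $G$, and put
\[
\cS_n:=\{\chi\in\cS:2^{-n}<|\chi'(0)|\le2^{1-n}\}.
\]

\begin{lem}\label{return}
If $0\le t<\delta(G)$, then $\#\cS_n\ge2^{tn}$ for infinitely many $n$.
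\end{lem}

\begin{proof}
Take $t'\in(t,\delta(G))$, and take $x\in J(G)$ and $r$ with $\sum_{\varphi\in\cB(x,r)}|\varphi'(x)|_s^{t'}=\infty$. Choose a disk $W_0\Subset\D\setminus\{0\}$ which meets $J(f)$, and choose $m$ with $f^m(W_0)\supset J(G)$. Let $q:=\#\CV(f^m)$. The family $\cB(x,r)$ is equicontinuous at $x$. So there is a disk $B\subset B_s(x,r/2)$ about $x$ such that, for all $\varphi\in\cB(x,r)$, every component of $f^{-m}(\varphi(B))$ which meets $W_0$ lies in $\D\setminus\{0\}$.

By Montel's theorem, some $g\in G$ maps $B$ onto an open set meeting $J(f)$. Since $J(f)$ is perfect, $g$ has an inverse branch with values in $B$ on a disk meeting $J(f)$. Lemma~\ref{access} now gives inverse branches $\alpha_0,\ldots,\alpha_q:2\D\to B$ of $G$ with disjoint images.

Let $\varphi\in\cB(x,r)$. For some $j$, the simply connected domain $\varphi(\alpha_j(2\D))$ contains no critical value of $f^m$. Since $\varphi(\alpha_j(0))\in J(G)$, there is an inverse branch $\beta$ of $f^m$ on this domain which sends $\varphi(\alpha_j(0))$ into $W_0$. Then $\chi:=\beta\circ\varphi\circ\alpha_j$ belongs to $\cS$. By Koebe's theorem, and because $f^m$ is Lipschitz, $|\chi'(0)|\ge c|\varphi'(x)|_s$ with $c>0$ independent of $\varphi$. The pair $(\chi,j)$ determines $\varphi$. Hence $\sum_{\chi\in\cS}|\chi'(0)|^{t'}=\infty$.

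If all the sets $\cS_n$ are finite, the lemma follows. If one of them is infinite, then composing its elements on the right with powers of $\eta$ shows that $\cS_n$ is infinite for infinitely many $n$.
\end{proof}

\begin{dfn}
Two univalent maps $\theta,\tilde\theta:2\D\to\frac12\D$ are \emph{linked} if there are univalent maps $H,\tilde H:2\D\to\C$ such that $H\circ\theta=\tilde H\circ\tilde\theta$.
\end{dfn}

\begin{lem}\label{expsep}
A system in which no two distinct members are linked is exponentially separated.
\end{lem}

\begin{proof}
Consider words $u,v$ with different last letters and $|\theta_v'(0)|\le|\theta_u'(0)|$, and put $F_{u,v}:=(\theta_u-\theta_v)/\theta_u'(0)$. By Koebe's theorem, the functions $F_{u,v}-F_{u,v}(0)$ are locally uniformly bounded on $2\D$.

We claim that no sequence of functions $F_{u,v}$ tends to $0$. If one did, we could assume that $u=u'i$ and $v=v'j$ with $i\ne j$ fixed. By Koebe's theorem, along a subsequence the univalent maps
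\[
\frac{\theta_{u'}-\theta_u(0)}{\theta_u'(0)}\qquad\text{and}\qquad\frac{\theta_{v'}-\theta_u(0)}{\theta_u'(0)}
\]
would converge on $2\D$ to maps $H$ and $\tilde H$, with $H$ univalent and $H\circ\theta_i=\tilde H\circ\theta_j$. Then $\tilde H$ is non-constant, hence univalent, and so $\theta_i$ and $\theta_j$ are linked. This proves the claim.

Thus the $F_{u,v}$ form a normal family, and each limit is either $\infty$ or a holomorphic function which is not identically zero. By Hurwitz's theorem and compactness, there are $k\ge1$ and $c>0$ such that each $F_{u,v}$ satisfies $|F_{u,v}(z)|\ge c\prod_l|z-z_l|$ on $\overline\D$, with at most $k$ points $z_l$. Consequently, on any continuum of diameter $s$ in $\overline\D$, the maximum of $|F_{u,v}|$ is at least $c's^k$.

Two distinct words of length $m$ can be written, in some order, as $uw$ and $vw$ with $u,v$ as above. Then $\theta_{uw}-\theta_{vw}=\theta_u'(0)\,F_{u,v}\circ\theta_w$. Both $|\theta_u'(0)|$ and the diameter of $\theta_w([-1,1])$ are at least $e^{-O(m)}$, and the lemma follows.
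\end{proof}

The next proposition is the main step in the proof of Theorem~\ref{main}.

\begin{prop}\label{system}
Let $0\le t<\delta(G)$. There is an exponentially separated system $\Theta$ of inverse branches of $G$, with no common fixed point, such that
\begin{equation}\label{eq:big}
\sum_{\theta\in\Theta}\min_{\overline\D}|\theta'|^t>1 .
\end{equation}
If $d(G)=2$, one of its members has a non-real multiplier at its fixed point.
\end{prop}

\begin{proof}
Fix $t_1\in(t,\delta(G))$. By Lemma~\ref{return}, there are arbitrarily large $n$ for which we can choose distinct $\chi_1,\ldots,\chi_N\in\cS_n$ with $N=\lceil2^{t_1n}\rceil$. Put $\ell:=\lceil\sqrt n\,\rceil$. Let $\chi_0:=\eta^k$, where $k$ is chosen so that $|\chi_0'(0)|$ is comparable to $2^{-n}$. If $d(G)=2$, then $\eta'(0)\notin\R$, so after replacing $k$ by $k+1$ if necessary we have $\eta'(0)^{\ell+k}\notin\R$. Define
\[
\theta_i:=\eta^\ell\circ\chi_i\qquad(0\le i\le N).
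\]
Let $A_i\in G$ satisfy $A_i\circ\chi_i=\id$, so that $A_i\circ f^\ell\circ\theta_i=\id$. The map $A_i$ is injective on $\chi_i(2\D)\subset\D$, which contains a disk of radius comparable to $2^{-n}$. So $A_i$ is $\ell$-admissible for large $n$. The sets $\theta_i(2\D)$ shrink uniformly to $0$ as $n\to\infty$. By Koebe's theorem there is $C\ge1$, independent of $n$, such that $|\theta_j'(0)/\theta_i'(0)|\le C$ for all $i,j$.

We claim that, for large $n$, each $\theta_i$ is linked to at most $M$ of the maps $\theta_j$, where $M$ does not depend on $n$. Put $\rho:=1/(40C)$ and $D:=\rho^2\D$, and let $\e$ be given by Proposition~\ref{cancel} for this disk.

Fix $i$, and suppose that $H\circ\theta_i=\tilde H\circ\theta_j$ with $H,\tilde H$ univalent on $2\D$. At the points $a:=\theta_i(0)$ and $b:=\theta_j(0)$, which are close to $0$, we have $H(a)=\tilde H(b)$ and $|H'(a)|\le C|\tilde H'(b)|$. By Koebe's theorems, $H(\rho\D)\subset\tilde H(2\D)$. Hence $T_j:=\tilde H^{-1}\circ H$ is univalent on $\rho\D$, and
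\[
T_j\circ\theta_i=\theta_j,\qquad T_j(a)=b,\qquad C^{-1}\le|T_j'(a)|\le C .
\]
For large $n$ it follows that $T_j(\frac\rho2\D)\supset D$.

The maps $T_j$ take values in $2\D$. By Montel's theorem there is $M$, depending only on $\rho$ and $\e$, such that among any $M+1$ of them two, say $T_j$ and $T_{j'}$, differ by less than $\e$ on $\frac\rho2\D$. Then $T:=T_{j'}\circ T_j^{-1}$ satisfies $|T-\id|<\e$ on $D$, and $T\circ\theta_j=\theta_{j'}$. Therefore
\[
A_{j'}\circ f^\ell\circ T=A_j\circ f^\ell
\]
on $\theta_j(2\D)$, and hence on $D$. Proposition~\ref{cancel} gives $T=\id$, so $\theta_j=\theta_{j'}$ and $j=j'$. The claim is proved.

Linking is a symmetric relation. Selecting maps one at a time, beginning with $\theta_0$, we obtain a family $\Theta\ni\theta_0$ of at least $N/(M+1)$ maps, no two of which are linked. It is exponentially separated by Lemma~\ref{expsep}. The only fixed point of $\theta_0$ is $0$, and the other maps omit $0$. Finally $|\theta_i'|\ge2^{-n}e^{-O(\sqrt n)}$ on $\overline\D$. As $t_1>t$, this gives \eqref{eq:big} for large $n$.
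\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $t<\delta(G)$, and let $\Theta$ be as in Proposition~\ref{system}. By \eqref{eq:big}, $s(\Theta)>t$. The attractor $K_\Theta\subset\frac12\D$ lies in the closure of the backward orbit of $0$, hence in $J(G)$. Each of its points lies in $\theta_u(K_\Theta)$ for arbitrarily long words $u$, so $K_\Theta\subset J_r(G)$. If $d(G)=1$, then each $\theta\in\Theta$ maps the real set $J(G)\cap\D$, which accumulates at $0$, into $\R$, and so $\theta$ is real on $[-1,1]$. In both cases Theorem~\ref{black} gives $\HD(J_r(G))\ge\min\{t,d(G)\}$.

For the opposite inequality, note first that $\HD(J_r(G))\le d(G)$. Let $t>\delta(G)$, and let $Y$ be a countable dense subset of $J(G)$. For every $z\in J_r(G)$ there are $x\in Y$ and a rational $r$ such that $z\in\varphi(B_s(x,r/2))$ for infinitely many $\varphi\in\cB(x,r)$. These sets have diameter $O(|\varphi'(x)|_s)$, so the $t$-th powers of their diameters are summable. Hence $J_r(G)$ has $t$-dimensional Hausdorff measure zero.
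\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Let $0<t<\delta(G)$ and $z\in\oc$. If $z$ is a critical value of an element of $G$, then $\sum_gL_g(z,t)=\infty$. Otherwise $z\notin E(f)$, and some iterate of $f$ has a local inverse $\psi$ at $z$ with $\psi(z)\in\D$. With $\Theta$ as in Proposition~\ref{system}, the germs $\theta_u\circ\psi$ are distinct for distinct words $u$ of the same length. So $\sum_gL_g(z,t)=\infty$ by \eqref{eq:big}. Thus $s_0(G)\ge\delta(G)$.

Now let $z\in J(G)\setminus\PCV(G)$. All local inverses at $z$ of elements of $G$ extend to a fixed disk which misses $\PCV(G)$. They omit $\CV(f)$, because $g(\CV(f))\subset\PCV(G)$ for $g\in G$. By Lemma~\ref{koebe} they all belong to $\cB(z,r)$ for some small $r$. Hence $s_0(G)\le\delta(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cordisc}]
In each case we find a set $\cB(x,r)$ containing infinitely many branches whose derivatives at $x$ are bounded below. Then $\delta(G)=\infty$, and Theorem~\ref{main}(a) applies.

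In case (a), the limit is a non-constant rational map. We take $x\in J(G)$ which is not one of its critical values, and use local inverses which converge near $x$. In case (b), we take $x\in J(G)$ in the rotation domain and use the negative iterates of the rotation.

In case (c), let $h$ be the element, $z$ its fixed point and $\Delta$ a small linearizing disk at $z$. Let $r,x_n,\varphi_n$ be as in the definition of $z\in J_r(G)$, with $r<1$ and $x_n\to x$. Let $k_n$ be the largest integer for which the local inverse $h^{-k_n}$ maps $\varphi_n(B_s(x,r/2))$ into $\Delta$. By Koebe's theorem, the derivatives of $h^{-k_n}\circ\varphi_n$ at $x$ are bounded below. Since $k_n\to\infty$, these are inverse branches of maps of unbounded degree, so infinitely many of them are distinct.
\end{proof}

\section{Topological Pressure and Box Dimension}\label{s:pressure}

In this section $G=\langle f_1,\ldots,f_u\rangle$ and $t\ge0$ is fixed. For $g\in G_n$, the set $Z(g)$ of Definition~\ref{defP} has $O(n)$ points. It contains $\CV(g)$ and $g(\CV(g_0))$. So on a disk which misses $Z(g)$, all inverse branches of $g$ exist and omit $\CV(g_0)$, and Lemma~\ref{koebe} applies to them.

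\begin{lem}\label{path}
Fix $A>0$. If $g\in G_n$, and $a,b$ are at distance at least $n^{-A}$ from $Z(g)$, then
\[
|\log L_g(a,t)-\log L_g(b,t)|=O(\sqrt n\log n).
\]
\end{lem}

\begin{proof}
Write $\rho(w):=\dist(w,Z(g))$. By Lemma~\ref{koebe}, the gradient of $\log L_g(\cdot,t)$ is $O(1/\rho)$. Join $a$ and $b$ by geodesic segments to a point chosen uniformly at random on the sphere. The mean of the integral of $1/\rho$ over the first segment is at most a constant times
\[
\int_{\oc}\frac{d\,\mathrm{area}(w)}{\dist(w,a)\,\rho(w)} .
\]
The regions $\{\dist(w,a)<n^{-A}/2\}$ and $\{\rho<n^{-A-1}\}$ contribute $O(1)$. Outside them, the integral of $\dist(w,a)^{-2}$ is $O(\log n)$, and the integral of $\rho^{-2}$ is $O(n\log n)$. By the Cauchy--Schwarz inequality the whole integral is $O(\sqrt n\log n)$. The same bound holds for the second segment.
\end{proof}

For large $n$ and each $g\in G_n$, choose $a_g\in\D$ with $\dist(a_g,Z(g))\ge n^{-2}$. Put
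\[
\Lambda_n:=\sum_{g\in G_n}L_g(a_g,t),\qquad P(t):=\limsup_{n\to\infty}\frac1n\log\Lambda_n .
\]
By Lemma~\ref{path}, $P(t)$ depends neither on the points $a_g$ nor on the conjugation made in Section~\ref{s:marker}.

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Lemma~\ref{path} gives $P_z(t)\le P(t)$ for all $z$, with equality if $z\notin\PCV(G)$. The $n^{-2}$-neighborhood of $Z(g)$ has area $O(n^{-3})$. Consider the set of $z$ for which the maps $g$ with $\dist(z,Z(g))<n^{-2}$ contribute more than half of $\Lambda_n$. By Markov's inequality it has area $O(n^{-3})$. The Borel--Cantelli lemma now gives $P_z(t)=P(t)$ for almost every $z$.

Let $t<\delta(G)$, and let $\Theta$ be as in Proposition~\ref{system}. The maps $\theta_u$ with $|u|=m$ are distinct inverse branches of elements of $\bigcup_{m\le n\le Cm}G_n$, where $C$ depends only on $\Theta$. By \eqref{eq:big}, the sum $\sum_{m\le n\le Cm}\Lambda_n$ grows exponentially in $m$. Hence $P(t)>0$.

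Conversely, suppose that $P(t)>0$. For $g\in G_n$, let $\kappa$ be given by Lemma~\ref{avoid} for the set $Z(g)$, with a common bound $N=O(n)$. For each inverse branch $\varphi$ of $g$ on $\kappa(4\D)$, the map $\varphi\circ\kappa$ omits $\CV(g_0)$. By Lemma~\ref{koebe} it belongs to $\cB(0,r)$, for a fixed small $r$. There are $O(n)$ possibilities for $\kappa$, and the pair $(\varphi\circ\kappa,\kappa)$ determines $\varphi$ and $g$. Applying Lemma~\ref{path} to the points $\kappa(0)$ and $a_g$, we get
\[
\sum_{\psi\in\cB(0,r)}|\psi'(0)|_s^t\ge e^{-O(\sqrt n\log n)}\Lambda_n
\]
for all large $n$. So the series diverges, and $t\le\delta(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(d)]
By part (a), it suffices to show that the upper box dimension of $J(G)$ is at most $t$ whenever $t>\delta(G)$. Let $\Upsilon>1$ be a common Lipschitz constant of the generators. We may assume that the radius $R$ in the definition of exponential shrinking satisfies $\Upsilon R<1$. Below, $c$ and $C$ denote positive constants independent of $x$ and $r$.

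Let $r$ be small and let $x\in J(G)$. By \eqref{eq:bss} there is an infinite word $\omega$ such that $f_{\omega|_n}(x)\in J(G)$ for all $n$, where $\omega|_n$ is the initial segment of length $n$. For $s\in[r/2,r]$, let $n(s)$ be the least $n$ with $\diam f_{\omega|_n}(B_s(x,s))\ge R$. The Lipschitz bound and exponential shrinking give
\[
c\log(1/r)\le n(s)\le C\log(1/r).
\]
The function $n(\cdot)$ is monotone and integer valued. So it has a constant value $n$ on some interval $[s,s']$ with $s'-s\ge cr/n$. Put $g:=f_{\omega|_n}$. The set $g(B_s(x,s'))$ has diameter at most $\Upsilon R$, so Cauchy's estimate gives $|g'|_s\le Cn/r$ on $B_s(x,s)$.

Some geodesic segment in $B_s(x,s)$ has image of diameter at least $R/2$. For a suitable $c$, the diameters of the disks of radius $c/n$ about the points of $Z(g)$ add up to at most $R/4$. So the part of the image lying outside these disks has length at least $R/4$. Hence there is $y\in B_s(x,s)$ with
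\[
\dist(g(y),Z(g))\ge c/n,\qquad c/r\le|g'(y)|_s\le Cn/r .
\]
For each $n$, fix an $n^{-2}$-dense subset $Y_n$ of the sphere with $O(n^4)$ points. Take $a\in Y_n$ within $n^{-2}$ of $g(y)$. By Lemma~\ref{koebe}, there is $y'\in g^{-1}(a)\cap B_s(x,2r)$ with $|g'(y')|_s\le Cn/r$. Moreover $\dist(a,Z(g))\ge n^{-2}$.

Now let $x$ range over a maximal $5r$-separated subset of $J(G)$, of cardinality $N(r)$. The corresponding points $y'$ are distinct. By Lemma~\ref{path},
\[
N(r)\Bigl(\frac{cr}{\log(1/r)}\Bigr)^t\le
\sum_{c\log(1/r)\le n\le C\log(1/r)}e^{O(\sqrt n\log n)}\Lambda_n .
\]
Since $P(t)\le0$ by part (c), the right-hand side is at most $r^{-o(1)}$. Thus $N(r)\le r^{-t-o(1)}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corsh}]
Recall that $G$ is semi-hyperbolic if, for some $r>0$, the degrees of the maps $g:V\to B_s(x,r)$ are uniformly bounded, where $g\in G$, $x\in J(G)$, and $V$ is a component of $g^{-1}(B_s(x,r))$. Under the hypotheses of the corollary, $G$ has exponential shrinking by a theorem of Sumi \cite{S1} (see \cite[Theorem 3.3]{SU1}). This excludes superattracting fixed points from $J(G)$, so $E(G)\subset F(G)$. By Theorem~\ref{main}(b),(d), it remains to show that $J(G)\not\subset\PCV(G)$.

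Choose $g$, $x$ and $V$ so that the above degree is maximal. If $h\in G$, then every component of $h^{-1}(V)$ is a component of $(g\circ h)^{-1}(B_s(x,r))$. By maximality, $h$ has degree one on it. So the open set $V$, which meets $J(G)$, is disjoint from $\PCV(G)$.
\end{proof}

\section{Examples}\label{s:ex}

\begin{ex}[Quadratic polynomials]
Let $f_i(z)=z^2+c_i$, where $c_1,\ldots,c_u$ are distinct and $u\ge2$, and let $G=\langle f_1,\ldots,f_u\rangle$. The only integrable maps of this form are $z^2$ and $z^2-2$, and their composition $z^4-2$ is non-integrable. So Theorem~\ref{main} applies for \emph{every} choice of the parameters. The semigroup is free: if $A^2+c_i=B^2+c_j$ with $A,B$ monic and non-constant, then $(A-B)(A+B)$ is constant, so $A=B$ and $i=j$. Hence the pressure is the usual sum over all words.

Suppose that $\PCV(G)\cap\C$ is bounded, and fix $z\in\C\setminus\PCV(G)$. Let $g\in G_n$ and $N:=\deg g=2^n$. Then
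\[
\prod_{g(y)=z}|g'(y)|=N^N\prod_{g'(c)=0}|g(c)-z|\le(CN)^N .
\]
The points $y$ stay in a bounded set. So the inequality between arithmetic and geometric means gives $L_g(z,t)\ge c\,2^{n(1-t)}$. Therefore $P(t)\ge\log u+(1-t)\log2$, and $\delta(G)\ge2$. Consequently $\HD(J(G))=d(G)$.

For instance, take any two distinct $c_1,c_2\in[-1.7,-1.4]$. Both maps send $[-1.7,1.7]$ into itself, so the finite postcritical set is bounded. Let $\beta$ be the positive fixed point of $f_1$. The set $J(f_1)$ contains $\pm\beta$, the other real fixed point, and the non-real preimages of $-\beta$. So $d(G)=2$, and $\HD(J(G))=2$. This range of parameters includes parabolic, Collet--Eckmann and infinitely renormalizable maps.
\end{ex}

\begin{ex}[Random iteration]
Let $\Gamma$ be a compact family of polynomials of degree at least two, and suppose that the semigroup $G$ which it generates contains a non-integrable map. When the maps are composed at random, the probability $T_\infty(z)$ of escaping to infinity is locally constant on $F(G)$. The case where $T_\infty$ is continuous and $\HD(J(G))<2$ is singled out in \cite{SU1} as giving a planar analogue of the Cantor function. By Corollary~\ref{cordisc}(a), the inequality $\HD(J(G))<2$ can hold only if $\Gamma$ is finite or $J(G)$ lies in a line.
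\end{ex}

\begin{ex}[Monomials]\label{exmon}
Let $G=\langle z^3,\,e^{i\alpha}z^3,\,2z^3\rangle$ with $\alpha/\pi$ irrational. The modulus and the argument of the coefficient of an element determine the word, so $G$ is free. Each of the $3^n$ elements of $G_n$ has $3^n$ inverse branches near any point of $J(G)$, with derivatives comparable to $3^{-n}$. Hence $\delta(G)=2$.

On the other hand, $J(G)=\{z:\log|z|\in K\}$, where $K$ is the attractor of the maps $x\mapsto x/3$ and $x\mapsto(x-\log2)/3$. Thus $d(G)=2$, while $\HD(J(G))=1+\log2/\log3<2$. So Theorem~\ref{main} fails for this semigroup, all of whose elements are integrable.
\end{ex}

\end{document}
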